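\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{CA}{Corollary A}
\newtheorem*{CB}{Corollary B}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\on}{\operatorname}
\newcommand{\mc}{\mathcal}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hz}{\hat{\Z}}
\newcommand{\Fil}{\on{Fil}}
\newcommand{\dlog}{\on{dlog}}
\newcommand{\dR}{\mathrm{dR}}
\renewcommand{\H}{\on{H}}
\renewcommand{\phi}{\varphi}

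\title[The section conjecture with large fields of constants]{The section conjecture over function fields with large fields of constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the section conjecture for every non-isotrivial hyperbolic curve over a function field whose field of constants is a cyclotomic extension of a finitely generated field, or a tame extension of a discretely valued field of mixed characteristic. This covers $\Q^{\rm ab}(t)$ and $\Q_p^{\rm ur}(t)$, where the constants have cohomological dimension $1$. As a special case, the reduction of the section conjecture from finitely generated fields to number fields holds without the Bombieri--Lang conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Except for residue fields of valuations, all fields have characteristic $0$. Unless it is called stable, a curve is smooth and geometrically connected.

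\subsection{Sections over function fields}

Let $X$ be a hyperbolic curve over a field $K$, with completion $\bar X$. A \emph{Galois section} of $X$ is a continuous splitting of $\pi_1(X)\to G_K$, taken up to conjugation by $\pi_1(X_{\bar K})$. It \emph{comes from geometry} if its image lies in a decomposition group of a point of $\bar X(K)$, and it is \emph{geometric} if this point lies in $X$. We say that the section conjecture holds for $X$ if all of its Galois sections come from geometry. Grothendieck predicted this for $K$ finitely generated over $\Q$.

Suppose that $K$ is finitely generated over a field $k$. We call $X$ \emph{isotrivial} over $k$ if $X_{\bar K}$ descends to $\bar k$.

\begin{question*}
For which fields $k$ does the section conjecture hold for all non-isotrivial hyperbolic curves over finitely generated extensions of $k$?
\end{question*}

\subsection{Known results}

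For $k=\Q$, the problem has been approached by specializing sections to number fields. Sa\"idi \cite{sai16} reduced the projective case to number fields under a hypothesis on Tate--Shafarevich groups, and without it for isotrivial curves. Our starting point is the following result of Bresciani.

\begin{theorem*}[{\cite[Theorems A and B]{bre}}]
Let $X$ be a hyperbolic curve over a finitely generated extension $K$ of $\Q$, whose specializations over number fields satisfy the section conjecture. Then $X$ satisfies it in each of the following cases.
\begin{enumerate}[\rm(a)]
\item The weak Bombieri--Lang conjecture is true over finitely generated fields.
\item Some finite \'etale cover of $X_{\bar K}$ has a non-constant map to an abelian variety defined over $\bar\Q$.
\end{enumerate}
\end{theorem*}

Unconditional results for generic curves of large genus are due to Hain \cite{hai11}. Luo and Watanabe \cite{lw26} proved the conjecture for generic pointed curves of genus $\ge3$ over finitely generated fields. A proof of the conjecture for projective curves over finite extensions of $\Q_p$ has been announced in \cite{ope26}; we do not use it.

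Larger base fields have been considered for the reconstruction of a curve from its fundamental group. See Mochizuki \cite{moc03} for generalized sub-$p$-adic fields, and Tsujimura \cite{tsu26} for genus $0$ over a class of valued fields containing the tame extensions of $\Q_p$.

\subsection{New results}

\begin{definition*}
A field is \emph{admissible} if it embeds in a field of one of the following types:
\begin{enumerate}[(i)]
\item the maximal tamely ramified extension of a complete discretely valued field $k_0$ of positive residue characteristic;
\item the field $k_0(\mu_\infty)$, with $k_0$ finitely generated over $\Q$.
\end{enumerate}
\end{definition*}

Every field with a discrete valuation of positive residue characteristic is admissible. This includes finitely generated fields, $p$-adic fields and $\Q_p^{\rm ur}$. Further examples are $\Q^{\rm ab}$, the maximal pro-$\ell$ extension of a number field, and every Galois extension of a number field in which one prime has finite wild inertia.

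\begin{TA}
Let $k$ be an admissible field, $K$ a finitely generated extension of $k$, and $X$ a hyperbolic curve over $K$ which is not isotrivial over $k$. Then every Galois section of $X$ comes from a unique point of $\bar X(K)$.
\end{TA}

Nothing is assumed about the specializations of $X$. For the larger admissible fields no such assumption would be reasonable: the absolute Galois groups of $\Q^{\rm ab}$ and $\Q_p^{\rm ur}$ are projective, so every curve over these fields has Galois sections, whether or not it has points. The smallest case, $k=\Q$, already removes conditions (a) and (b) above.

\begin{CA}
Let $X$ be a hyperbolic curve over a finitely generated extension of $\Q$. If the specializations of $X$ over number fields satisfy the section conjecture, then so does $X$.
\end{CA}

For strictly local fields, we get a complete answer to the question.

\begin{CB}
Let $k$ be a complete discretely valued field with algebraically closed residue field. The section conjecture holds for all non-isotrivial hyperbolic curves over finitely generated extensions of $k$ if and only if the residue characteristic is positive.
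\end{CB}

Theorem A rests on a criterion for sections over $\bar k(C)$, where $C$ is a curve. Such a section $s$ defines a class $\xi_Y$ in the cohomology of the $p$-adic Tate module of the Jacobian of each cover $Y$ to which it lifts. We call $s$ \emph{Tate over $k$} if each $\xi_Y$ is unramified at almost all places and is fixed by an open subgroup of $G_k$ (see \S\ref{sect:tate}). Both the set of places and the subgroup may depend on $Y$.

\begin{TB}
Let $k$ be a field with a discrete valuation of residue characteristic $p>0$, and $F$ the function field of a curve over $\bar k$. A Galois section of a non-isotrivial projective curve of genus $\ge2$ over $F$ is geometric if and only if it is Tate over $k$.
\end{TB}

\subsection{Limits of the results}\label{sect:limits}

Isotrivial curves must be excluded from Theorem A. The quartic $x^4+py^4+p^2z^4=0$ has a Galois section over $\Q_p^{\rm ur}$, hence over $\Q_p^{\rm ur}(t)$. The Gauss valuation shows that it has no point over the latter field.

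Some condition on $k$ is needed as well. Consider the quartic
\[x^4+ty^4+t^2z^4+t^3x^2y^2=0.\]
It is a cyclic cover of the line whose branch points have non-constant cross-ratio, so it is not isotrivial. It has a Galois section over $\bar\Q(t)$, since the Galois group of this field is projective. The $t$-adic valuation shows that it has no point over $k(t)$ for any $k$. Thus the conclusion of Theorem A fails whenever $k\supseteq\bar\Q$.

We do not determine all the fields $k$ for which it holds, and we prove no case of the conjecture over number fields.

\subsection{Discussion of contents}

The proof of Theorem B has three steps. In \S\ref{sect:tate} we show that all the covers $Y$ have points over a single $p$-adic completion of $F$, and that these points satisfy an algebraic differential equation with increasing accuracy. By \S\ref{sect:manin}, their limit is algebraic over $F$. By \S\ref{sect:heights}, it is rational over $F$. In \S\ref{sect:spread} we show that sections over admissible constants are Tate.

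Several ideas are borrowed. Neighbourhoods of sections go back to Nakamura and Tamagawa \cite{tam97}. The plan of finding points on all covers over a $p$-adic field with imperfect residue field, and then passing to a limit, is Mochizuki's \cite{moc99}. The differential equation is Manin's \cite{man63}, and Proposition \ref{buium} is a case of a theorem of Buium \cite{bui92}, which we prove by his method. Lemma \ref{deep} is essentially in \cite{loo94} and \cite{moc96}.

Mochizuki obtains his points from the description of Kummer classes by Bloch and Kato, which requires a finite residue field. Proposition \ref{local} replaces it over arbitrary residue fields. The other contributions are the use of the Manin map to control the limit, the separation result in Proposition \ref{separate}, and the two arguments in \S\ref{sect:spread} which rule out ramification.

\subsection{Conventions}

A prime $p$ is fixed, equal to the residue characteristic when a valuation is given. For an abelian variety $A$ we write $T_pA$ and $V_pA$ for the Tate modules and $\delta$ for the Kummer map. The cyclotomic character has Hodge--Tate weight $1$. The letter $F$ always denotes the function field of a curve over an algebraically closed field.

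\section{Neighbourhoods and heights}\label{sect:heights}

\subsection{Neighbourhoods}

Let $s$ be a section of a projective curve $X$ of genus $\ge2$ over a field $K$. A \emph{neighbourhood} of $s$ is the cover $Y\to X$ given by an open subgroup containing the image of $s$. The curves $Y_{\bar K}$ are cofinal among the connected \'etale covers of $X_{\bar K}$, and $s$ is geometric if and only if $\varprojlim_Y Y(K)\neq\emptyset$.

Let $Y$ have genus $g$ and Jacobian $J_Y$. The map
\[j:Y\to J_Y,\qquad y\mapsto(2g-2)y-K_Y\]
is defined over $K$. It is birational onto its image, because no non-zero translation preserves $Y\subset\on{Pic}^1_Y$. Put $\xi_Y=j_*s\in\H^1(K,T_pJ_Y)$. We use three properties of these classes.

\begin{enumerate}[(N1)]
\item If $Y'\to Y$ has degree $d$, the norm of $\xi_{Y'}$ is $d\,\xi_Y$.
\item For each $n$ there is a neighbourhood $Y'\to Y$ such that $\delta(jy)\equiv\xi_Y\pmod{p^n}$ for every extension $M/K$ and every $y\in Y(M)$ which lifts to $Y'(M)$.
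\item The $p$-primary part of the class of $\on{Pic}^1_Y$ lies in the image of $\Q_p\xi_Y$ under $\H^1(K,V_pJ_Y)\to\H^1(K,J_Y[p^\infty])\to\H^1(K,J_Y)$.
\end{enumerate}

The first is immediate. For the second, pull back along $j$ the twist of $[p^n]:J_Y\to J_Y$ by $\xi_Y$. For the third, note that $j$ extends to a map $\on{Pic}^1_Y\to J_Y$ which is a twist of $[2g-2]$. Since the section $j_*s$ lifts along this map, the twist is given by its class modulo $2g-2$.

\subsection{Degenerations of covers}

Let $X$ be a projective curve of genus $\ge2$ over $F$.

\begin{lemma}\label{deep}
Every sufficiently deep \'etale cover of $X_{\bar F}$ has the following properties at all places: its stable reduction has no separating node, and the normalized components have genus $\ge2$.
\end{lemma}

\begin{proof}
A stable reduction is described by a family of vanishing cycles on a surface, and the stable reduction of a cover by the inverse image of that family. Both properties therefore pass to further covers.

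Take first the mod $2$ homology cover. A lift of a non-separating cycle is non-zero in integral homology, so it does not separate. The lifts of a separating cycle are the edges of a complete bipartite graph with at least two vertices on each side, so none of them separates.

Next take the mod $5$ homology cover, which has ramification index $5$ along each vanishing cycle. A component of genus $h$ with $n$ branches at nodes has $2h-2+\frac45n>0$. By Riemann--Hurwitz, the components above it have genus $\ge2$.
\end{proof}

\subsection{Separating points}

Call an $\bar F$-point of an abelian variety \emph{negligible} if its canonical height is zero. By the Lang--N\'eron theorem, this means that it is the sum of a torsion point and a constant point of the trace. Homomorphisms preserve negligible points.

\begin{proposition}\label{separate}
Assume that $X$ is not isotrivial. Let $(y_Y),(y'_Y)\in\varprojlim Y(\bar F)$, where $Y$ runs over a cofinal system of connected \'etale covers of $X_{\bar F}$. If $y_Y-y'_Y$ is negligible for every $Y$, then $(y_Y)=(y'_Y)$.
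\end{proposition}

\begin{proof}
Otherwise, choose $Y$ as in Lemma \ref{deep} with $y=y_Y\ne y'_Y=y'$, and let $g$ be its genus. Let $m$ be a prime. Each non-zero $\chi\in\H^1(Y,\Z/m)$ gives a cyclic cover $Y_\chi$ with two points $y_\chi\neq y'_\chi$. Their difference is negligible, being a norm from a deeper cover.

Pass to a finite extension of $F$ over which all these curves are semistable and all these points are rational. We divide intersection numbers and lengths by the degree of the extension. At a place $v$, let $\Gamma_v$ and $\Gamma_{\chi,v}$ be the metrized reduction graphs of $Y$ and $Y_\chi$, and let $\lambda_v$ be the total length of $\Gamma_v$. The sum $\lambda=\sum_v\lambda_v$ does not depend on $m$.

We use the Faltings--Hriljac formula on the minimal regular model, with the vertical correction written as in \cite{zha93}. It computes the canonical height of $y_\chi-y'_\chi$, and gives
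\begin{equation}\label{eq:height}
0=(\omega\cdot y_\chi)+(\omega\cdot y'_\chi)+2(y_\chi\cdot y'_\chi)-\sum_v r_{\chi,v}.
\end{equation}
Here $\omega$ is the relative dualizing sheaf, and $r_{\chi,v}$ is the effective resistance between the reductions of the two points. It is at most the diameter of $\Gamma_{\chi,v}$.

The map of stable models is an admissible cover, so it pulls $\omega$ back to $\omega$. Hence the first two terms of \eqref{eq:height} add up to $h=(\omega\cdot y)+(\omega\cdot y')$, which is independent of $m$ and $\chi$. It is positive by Arakelov's theorem \cite{ara71}, because $Y$ is not isotrivial. Thus $\sum_vr_{\chi,v}\ge h$ for every $\chi$.

Now fix $v$ and choose $\chi\neq0$ uniformly at random. An edge of the stable graph of length $l$ has one preimage of length $l/m$ if $\chi$ is non-zero on its vanishing cycle, and $m$ preimages of length $l$ otherwise. There are three cases.
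\begin{itemize}
\item If $\chi$ kills no vanishing cycle, the diameter is at most $\lambda_v/m$.
\item Suppose that $\chi$ kills a vanishing cycle, but is non-trivial on the subsurface belonging to some vertex. This vertex has a single preimage, so the diameter is at most $2\lambda_v$. There are at most $3g-3$ vanishing cycles, all non-zero modulo $m$, so this case has probability at most $(3g-3)/m$.
\item Otherwise $\chi$ factors through $\H_1(\Gamma_v)$, which has rank at most $g$. This has probability at most $m^{-g}\le m^{-2}$, and the diameter is at most $m\lambda_v$.
\end{itemize}
The expected value of $\sum_vr_{\chi,v}$ is therefore at most $6g\lambda/m$. For large $m$ this is less than $h$, a contradiction.
\end{proof}

\begin{corollary}\label{descent}
Let $s$ be a section of a non-isotrivial projective curve of genus $\ge2$ over $K=k(C)$. Let $k^+\supseteq k$ be algebraically closed and $F=k^+(C)$. If $s_F$ is geometric, then $s$ is induced by a unique $K$-rational point.
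\end{corollary}

\begin{proof}
The set $\varprojlim Y(F)$, taken over the neighbourhoods of $s$, is non-empty. If $(y_Y)$ and $(y'_Y)$ belong to it, then $jy_Y-jy'_Y$ is divisible by every power of $p$ in $J_Y(F)$, by (N2). It is therefore negligible, by Lang--N\'eron. By Proposition \ref{separate} the set has exactly one element. This element is fixed by $\on{Aut}(k^+/k)$, so it lies in $\varprojlim Y(K)$. Uniqueness follows, since each point inducing $s$ lifts to an element of the limit.
\end{proof}

\section{The Manin map}\label{sect:manin}

Fix a non-constant $t\in F$ and put $\partial=d/dt$. A \emph{differential field} will be an extension of $F$ with a derivation extending $\partial$.

\subsection{Definition}

We recall the standard construction; see for instance \cite{bp10}. Let $A$ be an abelian variety over $F$, spread out to an abelian scheme $\pi:A\to U$ over an affine curve. Let $\mc H$ be the dual of $\H^1_{\dR}(A/U)$, and $\mc W=\Fil^0\mc H$, so that $\mc H/\mc W=\on{Lie}A$. We keep the same letters for the generic fibres, and write $\nabla$ for covariant derivatives along $\partial$.

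Let $\mc D$ be a flat bundle on $U$. By the Leray spectral sequence, the flat extensions of $\mc O_A$ by $\pi^*\mc D$ which are split along the zero section are classified by horizontal maps $\mc H\to\mc D$. The identity of $\mc H$ gives
\[0\to\pi^*\mc H\to\mc L\to\mc O_A\to0.\]
Its Hodge subbundle $\Fil^0\mc L$ is an extension of $\mc O_A$ by $\pi^*\mc W$. The lifts of $1$ to $\Fil^0\mc L$ form the universal vector extension $A^\natural$ of $A$.

For a differential field $M$, applying $\nabla$ to such a lift gives a homomorphism
\[\dlog:A^\natural(M)\to\mc H_M,\]
which restricts to $\nabla$ on $\mc W_M$. Over $\C$, with the usual choice of sign, $A^\natural=\mc H/\H_1(A,\Z)$ and $\dlog(\exp v)=\nabla v$.

The map $\nabla:\mc W\to\mc H$ is a matrix over the Euclidean ring $F[\partial]$. Row reduction gives a linear differential operator $\Lambda:\mc H\to F^r$ whose kernel over a differentially closed field $M$ is exactly $\nabla\mc W_M$. The composite $\Lambda\circ\dlog$ descends to the \emph{Manin map}
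\[\mu:A(M)\to M^r.\]
It is a homomorphism, functorial in the differential field $M$.

\begin{theorem}[{Manin \cite{man63}, Chai \cite{cha91}; see \cite[Corollary K.3]{bp10}}]\label{kernel}
If $a\in A(\bar F)$ and $\mu(a)=0$, then $a$ is negligible.
\end{theorem}

\subsection{Limits}

Call a differential field $M$ \emph{normed} if it has a non-archimedean absolute value with $|p|<1$, and a constant $c$ with $|\partial f|\le c|f|$ for all $f$.

Fix a non-principal ultrafilter on $\mathbb N$. Let $M^*$ be the ring of bounded sequences in $M$, modulo those tending to $0$ along the ultrafilter. This is a differential field containing $M$. It is the residue field of a valuation ring of the ultrapower of $M$. Hence a sequence of $M$-points of a projective $F$-variety has a \emph{limit} over $M^*$, and limits commute with morphisms.

\begin{lemma}\label{bounded}
If $M$ is normed, then $\mu(A(M))$ is bounded. If $a_n\in A(M)$ has limit $a\in A(M^*)$, then $\mu(a)$ is the class of the sequence $\mu(a_n)$.
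\end{lemma}

\begin{proof}
Embed $A$ in a projective space. Over each standard affine chart $A^\natural\to A$ has a section, so on this chart $\mu$ is given by differential polynomials in the coordinates. Every point lies in a chart where its coordinates have absolute value $\le1$. Both assertions follow.
\end{proof}

\subsection{Solutions on a curve are algebraic}

\begin{proposition}[Buium]\label{buium}
Let $Y$ be a non-isotrivial projective curve of genus $\ge2$ over $F$, with Jacobian $J$, and let $\phi\in\mc H$. If $M$ is a differential field and $y\in Y(M)$ satisfies $\mu(jy)=\Lambda\phi$, then $y$ is algebraic over $F$.
\end{proposition}

\begin{proof}
We may take $M$ differentially closed. Then $jy$ has a lift $a\in J^\natural(M)$ with $\dlog a=\phi$. The equation $\dlog=\phi$ defines a vector field on $J^\natural$ lifting $\partial$. The Zariski closure $Z$ of $a$ over $F$ is invariant under this vector field.

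Suppose that $y$ is not algebraic, so that $Z$ dominates $j(Y)$. Spread these data out over a curve; by the Lefschetz principle, we may assume that the constants are $\C$. Near a general point $t_0$ of the base, the integral curves of the vector field are $\exp(v+\int\phi\,dt)$ with $v$ horizontal. The flow therefore gives biholomorphisms $J^\natural_{t_0}\to J^\natural_t$ for all $t$ in a disc, and they carry $Z_{t_0}$ to $Z_t$.

Choose a smooth algebraic curve $B\to Z_{t_0}$ which is non-constant in $J_{t_0}$. For $t$ near $t_0$, the flow gives a non-constant holomorphic map $B\to j(Y_t)$, which lifts to the normalization $Y_t$. By the big Picard theorem it extends to the completion of $B$. By the de Franchis--Severi theorem, this completion dominates only finitely many curves of genus $\ge2$. So $Y$ is isotrivial, a contradiction.
\end{proof}

\section{Tate classes}\label{sect:tate}

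Let $k$ be a field, $F$ the function field of a curve over $\bar k$, and $A$ an abelian variety over $F$. Put $V=V_pA$. A class $\xi\in\H^1(F,V)$ is \emph{Tate over $k$} if there are a finite extension $k'/k$, a curve $U/k'$ with $\bar k(U)=F$, and an abelian scheme over $U$ extending $A$, such that
\[\xi\in\H^1(U_{\bar k},V)^{G_{k'}}.\]
A section is \emph{Tate over $k$} if all the classes $\xi_Y$ are. By (N1), it is enough to check this for a cofinal system of neighbourhoods.

For the rest of this section, $k$ is complete and discretely valued, with algebraically closed residue field of characteristic $p$. We replace $k$ by finite extensions and shrink $U$ without comment.

\subsection{Results from $p$-adic Hodge theory}

We use the following theorems. In the first two, $S$ is a smooth, geometrically connected variety over a complete discretely valued field with perfect residue field.

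\begin{enumerate}[(H1)]
\item (\cite[Theorem 3.9]{lz17}, \cite[Theorem 1.1]{dllz23}.) A $\Q_p$-local system $E$ on $S$ which is de Rham at one closed point is de Rham everywhere. There is an exact tensor functor $D$ from de Rham local systems to \emph{algebraic} filtered flat bundles. Its analytification commutes with extension of the base field and with pullback to smooth rigid varieties. The representation $\H^i(S_{\bar k},E)$ is de Rham, with de Rham module $\H^i_{\dR}(S,D(E))$.

\item (\cite{pet23}.) Let $c$ be a rational point of $S$. Every finite-dimensional Galois subrepresentation of the ring of functions on the pro-algebraic completion of $\pi_1(S_{\bar k},c)$ is de Rham.

\item Let $L$ be a complete discretely valued field whose residue field has a finite $p$-basis. Let $L^{\rm pf}$ be the completion of the field obtained by adjoining compatible $p$-power roots of a lift of a $p$-basis. Consider a representation of $G_L$ which is potentially crystalline over $L^{\rm pf}$, with weights in $\{0,1\}$. Then it is potentially crystalline over $L$ \cite[Theorem 1.1]{mor14}, and so it comes from a $p$-divisible group over the integers of a finite extension of $L$ \cite{bt08}, \cite{gao20}.
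\end{enumerate}

\subsection{The differential equation of a Tate class}

A \emph{de Rham lift} of $\xi$ is a de Rham extension $0\to V\to E\to\Q_p\to0$ on $U$ whose class over $F$ is $\xi$.

\begin{lemma}\label{lift}
Every Tate class has a de Rham lift.
\end{lemma}

\begin{proof}
Choose $c\in U(k)$. Since the geometric monodromy is semisimple, $V=V_0\oplus V_1$ with $V_0$ geometrically constant and $\H^0(U_{\bar k},V_1)=0$. We treat the summands separately. By (H1), it is enough to find a lift which is de Rham at $c$.

For $V_0$, the Hochschild--Serre sequence gives a lift which is split at $c$. For $V_1$ it gives a unique lift $E$, and we may assume $\xi\ne0$. Send $e\in E_c$ to the function $\gamma\mapsto\gamma e-e$ on $\pi_1(U_{\bar k},c)$. This embeds $E_c$ equivariantly in the tensor product of $V_{1,c}$ with the ring in (H2). Hence $E_c$ is de Rham.
\end{proof}

The tower of isogenies $[p^n]$ defines an extension $0\to\pi^*V\to\mathbb L\to\Q_p\to0$ on $A$, whose pullback along a point $a$ has class $\delta(a)$. It is split along the zero section, so it is de Rham.

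\begin{lemma}\label{log}
There is an isomorphism of filtered flat bundles $\mc H\simeq D(V)$ under which $\mc L\simeq D(\mathbb L)$ as filtered flat extensions.
\end{lemma}

\begin{proof}
The flat extension $D(\mathbb L)$ is classified by a horizontal map $u:\mc H\to D(V)$. On a fibre $A_c$, the geometric invariants of $\mathbb L^\vee$ have dimension $1$. By (H1) the same holds for the horizontal sections of $D(\mathbb L)^\vee$. Hence the dual of $u$ is injective, and $u$ is an isomorphism.

Only $\Fil^0$ remains to be compared. The subbundle $\Fil^0D(\mathbb L)$ splits the coherent extension of $\mc O_A$ by $\pi^*(D(V)/\Fil^0)$. On a fibre, the class of this extension is the composite $\mc W\to\mc H\to D(V)/\Fil^0$. So $u(\mc W)\subseteq\Fil^0D(V)$, with equality for reasons of rank. Finally, a splitting is determined by its restriction to the zero section, where the two filtrations agree.
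\end{proof}

Given a de Rham lift $E$, choose a lift $e\in\Fil^0D(E)$ of $1$, and put
\[\phi(E)=\nabla e\in\mc H.\]
Modulo $\nabla\mc W$, this is independent of $e$ and additive in $E$. By (H1), its coordinates are algebraic functions on $U$.

\subsection{Tate classes at a Gauss point}

Let $L_0$ be the completion of the maximal unramified extension of $k(t)$ for the Gauss valuation. Embed $F$ in $\bar L_0$, and let $\mc F$ be the completion of $L_0F$. This field is unchanged by finite extensions of $k$.

The value group of $\mc F$ is divisible and its residue field is separably closed, so $G_{\mc F}$ is a pro-$p$ group. It is also the Galois group of a strict henselization of $F$, so $\on{Br}\mc F=0$ by Tsen's theorem. The derivation $\partial$ has norm $\le1$ on the completion of $L_0\bar k$, and hence is bounded on each finite extension of this completion. Thus $\mc F$ and its finite extensions are normed.

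\begin{proposition}\label{local}
Let $\xi\in\H^1(F,T_pA)$ be a class whose image in $\H^1(F,V)$ has a de Rham lift $E$.
\begin{enumerate}[\rm(a)]
\item The image of $\Q_p\xi$ in $\H^1(\mc F,A)$ is zero.
\item Let $a_n\in A(\mc F)$ satisfy $\delta(a_n)\equiv\xi\pmod{p^{e_n}}$, with $e_n\to\infty$. Then $\mu(a_n)$ converges to $\Lambda\phi(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be a finite extension of $L_0$, containing $k(U)$, over which $A$ is semistable. Its residue field is separably closed and has a $p$-basis with one element. Let $R$ be the ring of integers of $L$, and $\mc A$ the semi-abelian model of $A$. Let $\mc G$ be the connected $p$-divisible group of the formal group of $\mc A$, and put $V^0=V_p\mc G\subseteq V$.

\smallskip
\emph{Step 1.} We claim that, after a finite extension of $L$, there are an integer $m\ne0$, a class $\beta\in\varprojlim_n\H^1_{\rm fl}(R,\mc G[p^n])$ and a $G_L$-equivariant map $\iota:\Q_p(1)\to V^0$ with
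\begin{equation}\label{eq:flat}
m[E]=\beta+\iota_*\delta(p)\quad\text{in }\H^1(L,V).
\end{equation}
Here $\delta(p)\in\H^1(k,\Q_p(1))$ is the Kummer class of $p$.

Apply (H1) to $U_{L^{\rm pf}}$ and its tautological point. It shows that $E$ is de Rham as a representation of $G_{L^{\rm pf}}$.

The quotient $V/V^0$ is Cartier dual to the multiplicative part of the formal group of the dual abelian variety. Indeed, this part is orthogonal to $V^0$ by Tate's full faithfulness theorem \cite{tat67}, and the two have complementary dimensions. Thus $G_L$ acts trivially on $V/V^0$.

Over $L^{\rm pf}$, the representation $E/V^0$ has all weights $0$, so it is potentially unramified by Sen's theorem. By (H3) it comes potentially from a $p$-divisible group of dimension $0$, which is \'etale. So $G_L$ acts on $E/V^0$ through a finite group. This action is also unipotent, hence trivial. It follows that $E$ contains an extension $E^0$ of $\Q_p$ by $V^0$ which induces it.

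Over $L^{\rm pf}$, the representation $E^0$ is potentially semistable by the $p$-adic monodromy theorem, and $V^0$ is crystalline. The monodromy operator $N$ therefore sends all the lifts of $1$ to a single element $d\in D_{\rm pst}(V^0)$. If $\Phi$ is the Frobenius, the relation $N\Phi=p\Phi N$ gives $\Phi d=p^{-1}d$. As $\Fil^{-1}$ is the whole module, $d$ defines a map $\Q_p(1)\to V^0$, equivariant over a finite extension of $L^{\rm pf}$.

By Tate's theorem, this map factors through the multiplicative part of $\mc G$. That part is a power of $\mu_{p^\infty}$ over $R$, so the map is $G_L$-equivariant. The class $\delta(p)$ has non-zero monodromy. Hence, for a suitable multiple $\iota$ of our map, the extension $E^1=E^0-\iota_*\delta(p)$ has $N=0$.

By (H3), after enlarging $L$, we have $E^1=V_p\mc E$ for a $p$-divisible group $\mc E$ over $R$. By Tate's theorem, $\mc G$ maps to the connected part of $\mc E$, and this connected part maps trivially to $\Q_p/\Z_p$. So the connected part is isogenous to $\mc G$, and the \'etale quotient is $\Q_p/\Z_p$. The connected--\'etale sequence of $\mc E$ gives $\beta$, and the claim follows.

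\smallskip
\emph{Step 2.} Let $\mc F'$ be the completion of $L\bar k$, a finite extension of $\mc F$. The class $\delta(p)$ vanishes over $\bar k$. Since $\mc A$ is smooth and $R$ is strictly henselian, $\H^1_{\rm fl}(R,\mc A)=0$. By \eqref{eq:flat}, the image of $\Q_p\xi$ in $\H^1(\mc F',A)$ is zero. By corestriction, its image in $\H^1(\mc F,A)$ is killed by $[\mc F':\mc F]$. This image is divisible, which proves (a).

\smallskip
\emph{Step 3.} Put $k'=L^{\rm pf}$. Let $R'$ be its ring of integers, and $\mathbf C\supseteq\mc F'$ its completed algebraic closure. Choose a power $\epsilon$ of $p$ such that
\[|\epsilon^i\partial^if/i!|\le|p|^i|f|\qquad\text{for all }f\in\mc F',\ i\ge0.\]
Taylor expansion gives an isometric homomorphism
\[\tau:\mc F'\to\mathbf C\langle z\rangle,\qquad f\mapsto\sum_i\frac{\epsilon^i\partial^if}{i!}\,z^i,\]
under which $\partial$ becomes $\epsilon^{-1}d/dz$. It maps $R$ into the power series ring $B=R'[[pz]]$, and $L$ into $k'\langle z\rangle$. In particular, it defines a morphism from the closed unit disc $\mathbb B$ over $k'$ to $U_{k'}^{\rm an}$.

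The ring $B$ is complete, noetherian and local, with algebraically closed residue field, and $\mc G$ is connected. Kummer theory therefore identifies $\varprojlim\H^1_{\rm fl}(B,\mc G[p^n])$ with the group of $B$-points of the formal group \cite[Appendix]{mes72}. So $\tau^*\beta=\delta(b)$ for some $b\in\mc A(B)$. We regard $b$ as a morphism $\mathbb B\to A^{\rm an}_{k'}$ over $U$.

Pull \eqref{eq:flat} back to $\mathbb B$ and apply $D$. The term $\delta(b)$ gives $b^*\mc L$, by Lemma \ref{log}. The term $\iota_*\delta(p)$ is the pushout of a de Rham extension coming from the base field, so it has a horizontal lift of $1$ in $\Fil^0$. Hence a lift $b^\natural$ of $b$ satisfies $\dlog b^\natural\equiv m\phi(E)$ modulo $\nabla\mc W$, and
\[\mu(b)=m\Lambda\phi(E).\]

Let $M$ be the fraction field of $\mathbf C\langle z\rangle$. With the Gauss norm it is a normed differential field, and it contains $\mc F$ through $\tau$. We have $m\xi=\delta(b)$ in $\H^1(M,V)$. After multiplying $m$ and $b$ by a non-zero integer, the same equality holds in $\H^1(M,T_pA)$. Thus $ma_n-b\in p^{e_n}A(M)$. By Lemma \ref{bounded}, $m\mu(a_n)-\mu(b)$ tends to $0$, which proves (b).
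\end{proof}

\subsection{The limit point of a Tate section}

In the next statement the curve may be isotrivial.

\begin{corollary}\label{limit}
Let $s$ be a Tate section of a projective curve $X$ of genus $\ge2$ over $F$. Let $X=Y_0\leftarrow Y_1\leftarrow\cdots$ be a cofinal tower of neighbourhoods, and $E_i$ a de Rham lift of $\xi_{Y_i}$. There are a differential field $M$ and compatible points $y_i\in Y_i(M)$ such that
\[\mu(jy_i)=\Lambda\phi(E_i)\qquad\text{for all }i.\]
\end{corollary}

\begin{proof}
Since $G_{\mc F}$ is pro-$p$, the class of $\on{Pic}^1_{Y_n}$ over $\mc F$ is $p$-primary. It vanishes by (N3) and Proposition \ref{local}(a). As $\on{Br}\mc F=0$, the curve $Y_n$ has a divisor of degree $1$ over $\mc F$, hence a closed point of degree prime to $p$. Such a point $x_n$ is $\mc F$-rational.

For $n\ge i$, let $x_{n,i}$ be the image of $x_n$ in $Y_i$. By (N2) and Proposition \ref{local}(b), $\mu(jx_{n,i})$ converges to $\Lambda\phi(E_i)$ as $n\to\infty$. Take $M=\mc F^*$, let $y_i$ be the limit of the $x_{n,i}$, and apply Lemma \ref{bounded}.
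\end{proof}

\section{Spreading out sections}\label{sect:spread}

In this section, $k$ is one of the fields (i), (ii) in the definition of admissibility. In case (i) we assume that the residue field of $k_0$ is algebraically closed. Finite extensions of $k$ have the same form for a larger $k_0$, and we enlarge $k_0$ whenever we need a variety to be defined over it.

Let $s$ be a section of a projective curve of genus $\ge2$ over $K=k(C)$. We show that $s$ becomes Tate over $k_0$ after base change to $\bar k(C)$. For a neighbourhood $Y$, fix an affine open subset $U\subseteq C$ where $Y$ has good reduction, and put $V=V_pJ_Y$.

\subsection{Tame extensions}

In case (i), $G_k$ is a normal subgroup of $G_{k_0}$, and the quotient has order prime to $p$. So in any $p$-adic representation of $G_{k_0}$, a vector fixed by $G_k$ is fixed by an open subgroup of $G_{k_0}$. It remains to show that $\xi_Y$ is unramified on $U$. The usual weight argument is not available, since the Tate module of an ordinary abelian variety over $k$ contains $\Q_p(1)$.

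\begin{lemma}\label{gm}
In case (i), let $Z$ be a projective curve of genus $\ge2$ over $k$, and $h:\pi_1(\mathbb G_{m,k})\to\pi_1(Z)$ a homomorphism over $G_k$. Then the map $\iota:\Q_p(1)\to V_pJ_Z$ induced by $j_*h$ is zero.
\end{lemma}

\begin{proof}
The map $h$ gives a section of the constant curve $Z$ over $\bar k(t)$. It has a cofinal system of neighbourhoods which are \'etale covers of $Z\times\Gm$ defined over $k$. Their classes are unramified on $\Gm$ and fixed by $G_k$, so the section is Tate over $k_0$.

Let $\mc K$ be the Kummer extension of $\Q_p$ by $\Q_p(1)$ on $\Gm$. Then $E=\iota_*\mc K$ is a de Rham lift of $\xi_Z$. As $\mc K$ is geometrically non-split, (H1) shows that $D(\mc K)$ has no horizontal lift of $1$. Hence $\phi(E)=f\cdot\lambda$, where $f$ is a non-zero function and the constant vector $\lambda$ spans the image of $D(\iota)$. Suppose that $\iota\ne0$. Then $\lambda\notin\mc W$, because $D(\iota)$ is strict and $\Fil^0D(\Q_p(1))=0$.

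Corollary \ref{limit} gives a point $y\in Z(M)$ with $\mu(jy)=\Lambda\phi(E)$. For a constant abelian variety, $\mc W$ is stable under $\nabla$, and $\dlog$ modulo $\mc W$ is the usual logarithmic derivative. Thus, if $g$ is the genus of $Z$,
\[(2g-2)\langle\eta,\partial y\rangle=f\langle\eta,\lambda\rangle\qquad\text{for all }\eta\in\H^0(Z,\Omega^1_Z).\]
So $\partial y\ne0$, and the canonical map sends $y$ to the constant point $[\lambda]$. The canonical map is finite, so $y\in Z(\bar k)$ and $\partial y=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{tame}
In case (i), the section $s_{\bar k(C)}$ is Tate over $k_0$.
\end{proposition}

\begin{proof}
Let $c$ be a closed point of $U$, which we may assume to be rational. A local parameter identifies $G_{K_c}$ with $\pi_1(\mathbb G_{m,k})$. Composing $s$ with specialization gives a homomorphism $\pi_1(\mathbb G_{m,k})\to\pi_1(Y_c)$. By Lemma \ref{gm}, $\xi_Y$ vanishes on the inertia group at $c$. Hence $\xi_Y$ comes from $\H^1(U,V)$. Its image in $\H^1(U_{\bar k},V)$ is fixed by $G_k$, and therefore by an open subgroup of $G_{k_0}$.
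\end{proof}

\subsection{Cyclotomic extensions}

In case (ii), we also embed $k_0$ in a finite extension of $\Q_p$. The following is standard.

\begin{lemma}\label{weights}
Let $W$ be a Hodge--Tate representation of $G_{k_0}$, pure of weight $w$. If $w$ is odd, then $W^{G_k}=0$. If $w=0$, an open subgroup of $G_{k_0}$ acts trivially on $W^{G_k}$.
\end{lemma}

\begin{proof}
The action on $W^{G_k}$ factors through an open subgroup of $\hz^\times$. The factors prime to $p$ have finite image, so an open subgroup acts through the $p$-adic cyclotomic character. By the Hodge--Tate property, $W^{G_k}$ is a sum of twists $\Q_p(i)$ for a smaller open subgroup. Purity gives $w=-2i$.
\end{proof}

In particular, $(V_pA)^{G_k}=0$ for every abelian variety $A$ over $k$. This will take care of the places of good reduction. At the other places, inertia could wind around the dual graph. We exclude this with an argument in the style of Smith theory.

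\begin{lemma}\label{loops}
In case (ii), let $Z_0$ be a stable curve over $k$ whose normalized geometric components have genus $\ge2$. Let $h:\hz\times G_k\to\pi_1(Z_0)$ be a homomorphism over $G_k$. Then $u=h(1)$ has trivial image in $\H_1(Z_{0,\bar k},\Q_p)$.
\end{lemma}

\begin{proof}
The class of $u$ is fixed by $G_k$, and the Tate modules of the components have no invariants. So it is enough to show that the image of $u$ in the homology of the dual graph is zero. Suppose that it is not.

Replace the geometric fundamental group by its maximal pro-$p$ quotient $\Delta$, and let $\Delta_n$ be the Frattini series of $\Delta$. The subgroups $\Delta_n\cdot\on{im}(h)$ define a tower of geometrically connected \'etale covers $Z_n$, with dual graphs $\Gamma_n$. The element $u$ gives $G_k$-invariant cycles $z_n\in\H_1(\Gamma_n,\Z_p)$, which are compatible with pushforward.

The largest power of $p$ dividing $z_n$ does not increase with $n$. After dropping the first terms of the tower, we may assume that it is a constant $p^a$. Let $\bar z_n\neq0$ be the reduction of $p^{-a}z_n$ modulo $p$. Enlarge $k$ so that $G_k$ acts trivially on $\Gamma_0$, and let $P$ be a $p$-Sylow subgroup of $G_k$.

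Delete from $\bar z_n$ the edges which are not fixed by $P$. These come in orbits of size divisible by $p$, so what remains is again a cycle, and its pushforward is still $\bar z_0$. Hence the fixed graph $\Gamma_n^P$ contains a closed path whose image in $\Gamma_0$ is not null-homotopic. In particular, some vertex of $\Gamma_n^P$ has two $P$-fixed half-edges with distinct images in $\Gamma_0$. For each $n$ there are finitely many such pairs, so we may choose them compatibly.

We obtain a normalized component $Z$ of $Z_0$, two distinct points $x,x'\in Z(k)$, and a tower of covers of $Z$ over $\bar k^P$ with compatible rational points above both $x$ and $x'$. Let $\Delta_Z\subseteq\Delta$ be the geometric pro-$p$ fundamental group of $Z$, which is a free pro-$p$ factor of $\Delta$. Geometrically, our tower corresponds to the intersection of $\Delta_Z$ with a conjugate of $\overline{\langle u\rangle}$. This intersection is trivial, because $\overline{\langle u\rangle}$ injects into $\H_1(\Gamma_0,\Z_p)$ and $\Delta_Z$ maps to zero. So the tower is the universal pro-$p$ cover. Consequently, the geometrically pro-$p$ sections $s_x$ and $s_{x'}$ have representatives which agree on $P$.

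We may assume that $Z$, $x$ and $x'$ are defined over $k_0$. The two sections give a homomorphism $G_{k_0}\to\on{Aut}(\Delta_Z)^2$ with virtually pro-$p$ image. After a finite Galois extension the image is pro-$p$, and then $P$ and $G_k$ have the same image. Since $\Delta_Z$ has trivial centre, $s_x=s_{x'}$ on $G_k$.

For $\sigma\in G_{k_0}$, the element $\gamma=s_x(\sigma)^{-1}s_{x'}(\sigma)\in\Delta_Z$ therefore centralizes $s_x(G_k)$. If $\gamma\ne1$, choose an open characteristic subgroup $N\subseteq\Delta_Z$ which does not contain $\gamma$. Then $\gamma$ is a non-zero $G_k$-invariant element of the abelianization of $N\langle\gamma\rangle$. This is the Tate module of a Jacobian, which contradicts Lemma \ref{weights}.

Thus $s_x=s_{x'}$ on $G_{k_0}$. Over a sub-$p$-adic field, distinct points of a hyperbolic curve have distinct geometrically pro-$p$ sections \cite[Theorem C]{moc99}. So $x=x'$, a contradiction.
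\end{proof}

\begin{proposition}\label{cyclotomic}
In case (ii), the section $s_{\bar k(C)}$ is Tate over $k_0$.
\end{proposition}

\begin{proof}
It is enough to treat neighbourhoods $Y$ as in Lemma \ref{deep}. Let $c$ be any place of $K$, with inertia group $I$. We claim that $\xi_Y$ vanishes in $\H^1(I,V)$.

This can be checked after a finite extension of $K_c$. So we may assume that $K_c=k((t))$, and that $Y$ has a rational point $y$ and stable reduction $Z_0$. As $k$ contains all roots of unity, $G_{K_c}=\hz\times G_k$. Composing $s$ with specialization gives a homomorphism $h$ as in Lemma \ref{loops}.

The group $\H^1(I,V)$ is the space of coinvariants $V_I=\H_1(Z_{0,\bar k},\Q_p)$. Kummer classes vanish in it, and the section of $y$ maps $I$ trivially to $\pi_1(Z_0)$. Therefore $\xi_Y$ restricts to $2g-2$ times the class of $h(1)$, where $g$ is the genus of $Y$. This is zero by Lemma \ref{loops}, and the claim follows.

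Hence $\xi_Y$ is unramified on $U$, and it gives a $G_k$-invariant element of
\[W=\ker\Big(\H^1(U_{\bar k},V)\to\bigoplus_{c\notin U}\H^1(I_c,V)\Big).\]
The representation $W$ is pure of weight $0$ \cite[Th\'eor\`eme 3.2.3]{del80}, and it is Hodge--Tate by (H1). Lemma \ref{weights} completes the proof.
\end{proof}

\section{Proofs of the main theorems}

We start with Theorem B, on which the other statements depend.

\begin{TB}
Let $k$ be a field with a discrete valuation of residue characteristic $p>0$, and $F$ the function field of a curve over $\bar k$. A Galois section of a non-isotrivial projective curve of genus $\ge2$ over $F$ is geometric if and only if it is Tate over $k$.
\end{TB}

\begin{proof}
If the section is geometric, each $\xi_Y$ is the Kummer class of a point, and so it is Tate.

Conversely, let $s$ be a Tate section. Embed $k$ in a complete discretely valued field with algebraically closed residue field. The section remains Tate after the corresponding extension of constants. By Corollary \ref{descent}, we may thus assume that $k$ is as in \S\ref{sect:tate}.

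Lemma \ref{lift} and Corollary \ref{limit} give compatible points $y_i\in Y_i(M)$ with $\mu(jy_i)=\Lambda\phi(E_i)$. The curves $Y_i$ are not isotrivial, so each $y_i$ is algebraic over $F$ by Proposition \ref{buium}. We regard $(y_i)$ as an element of $\varprojlim Y_i(\bar F)$.

Let $\sigma\in G_F$. It commutes with $\partial$ and fixes $\Lambda\phi(E_i)$, so $\mu(j\sigma y_i-jy_i)=0$. By Theorem \ref{kernel}, $\sigma y_i-y_i$ is negligible for every $i$. By Proposition \ref{separate}, $\sigma y_i=y_i$ for every $i$. Hence $\varprojlim Y_i(F)\ne\emptyset$, and $s$ is geometric.
\end{proof}

\begin{TA}
Let $k$ be an admissible field, $K$ a finitely generated extension of $k$, and $X$ a hyperbolic curve over $K$ which is not isotrivial over $k$. Then every Galois section of $X$ comes from a unique point of $\bar X(K)$.
\end{TA}

\begin{proof}
Finitely generated extensions of admissible fields are admissible. This is clear for type (ii). For type (i), extend the valuation of $k_0$ to a discrete valuation on a finitely generated extension, and complete.

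Some coordinate $t_1\in\bar K$ of the moduli point of $X$ is transcendental over $k$. Complete it to a transcendence basis by elements $t_2,\dots,t_d\in K$, and replace $k$ by the algebraic closure of $k(t_2,\dots,t_d)$ in $K$. Now $K=k(C)$ for a curve $C$, and $X$ is still not isotrivial. Let $s$ be a section.

Suppose first that $X$ is projective. Embed $k$ in a field $k^+$ of type (i) or (ii), where in the first case we may take the residue field of $k_0$ to be algebraically closed. By Propositions \ref{tame} and \ref{cyclotomic}, the base change of $s$ to $\overline{k^+}(C)$ is Tate over $k_0$. In both cases $k_0$ has a discrete valuation of residue characteristic $p$, so this base change is geometric by Theorem B. Corollary \ref{descent} concludes.

In general, choose a Galois \'etale cover of $X_{\bar K}$, of genus $\ge2$, which is ramified at every puncture. Its completion is not isotrivial: otherwise the Galois action on it, the quotient curve and the branch locus would all descend to $\bar k$. By de Franchis--Severi, the completion $\bar Y$ of every sufficiently deep neighbourhood $Y$ of $s$ is then not isotrivial.

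By the projective case, the section of $\bar Y$ induced by $s$ comes from a unique point of $\bar Y(K)$. By uniqueness, these points are compatible. The image of $s$ therefore fixes a closed point of the normalization of $\bar X$ in the universal cover of $X$, which means that $s$ comes from geometry. Any point of $\bar X(K)$ from which $s$ comes gives such a compatible system, so the point is unique.
\end{proof}

\begin{proof}[Proof of Corollary A]
If $X$ is not isotrivial over $\Q$, apply Theorem A with $k=\Q$. Otherwise $X_{\bar K}$ has a finite \'etale cover of positive genus defined over $\bar\Q$. This cover maps non-trivially to the Jacobian of its completion, so \cite[Theorem B]{bre} applies.
\end{proof}

\begin{proof}[Proof of Corollary B]
In positive residue characteristic, $k$ is admissible and Theorem A applies. In residue characteristic $0$, Hensel's lemma shows that $k$ contains $\bar\Q$, and the second quartic of \S\ref{sect:limits} is a counterexample.
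\end{proof}

\end{document}
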